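\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathcal{T}}
\def\WW{\mathcal{W}}
\def\CK{\bar{\mathcal{C}}_K}
\DeclareMathOperator{\acc}{acc}

\title[Infinite staircases for polydisks and rational toric domains]{The classification of infinite staircases for four-dimensional polydisks and rational convex toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
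\begin{abstract}
We find all $\beta\geq 1$ for which the capacity function $C_\beta$ for symplectic embeddings of ellipsoids into dilates of the polydisk $P(1,\beta)$ has an infinite staircase. They form a Cantor set with explicit gaps, from which one sequence of rational numbers is removed. For every $\beta$ we also compute $C_\beta$ on the whole interval below the only possible accumulation point, and we deduce Usher's conjectural formula for his staircases. Part of the argument applies to all convex toric domains of finite type. For these we show that an infinite staircase never accumulates at a rational point, and we prove the conjecture of Cristofaro-Gardiner, Holm, Mandini and Pires that a rational domain with an infinite staircase has a reflexive moment polygon up to scale.
\end{abstract}
\maketitle

\section{Introduction}

McDuff and Schlenk \cite{MS} discovered that the size of the smallest ball containing a symplectic image of the ellipsoid
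\[ E(1,\alpha)=\{(w,z)\in\C^2\mid \pi|w|^2+\pi|z|^2/\alpha\leq 1\}\]
is a function of $\alpha$ with infinitely many corners, an ``infinite staircase.'' Our main subject is the corresponding function for the polydisks $P(a,b)=\{\pi|w|^2\leq a,\ \pi|z|^2\leq b\}$, namely
\[ C_\beta(\alpha)=\inf\{\lambda\mid E(1,\alpha)\text{ embeds symplectically into }P(\lambda,\lambda\beta)\}\qquad(\alpha,\beta\geq 1).\]
It has an infinite staircase for $\beta=1$ \cite{FM}, and has none for integers $\beta\geq 2$ \cite{CFS}. Usher \cite{U} computed $C_\beta$ on $[1,3+2\sqrt2]$ for all $\beta$, and found infinite staircases for a doubly indexed family of quadratic irrationals $\beta=L_{n,k}$. Another example was found in \cite{FHM}. For one-point blowups of $\C P^2$ the parameters with infinite staircases were classified in \cite{BHM,MM,MMW,MPW}. A parallel answer for polydisks is predicted in \cite{FHM,MPW}, and the problem is recorded as open in \cite{M1}.

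We give this classification here, and we extend Usher's computation from $[1,3+2\sqrt2]$ to the entire interval below the accumulation point. Both results rest on the fact that, in this range, the only obstructions come from curves that meet a nodal anticanonical curve in the simplest possible way. The same fact settles the existence of infinite staircases for all rational convex toric domains.

\subsection{Initial background and notation}\label{init}

For a rational surface with canonical class $K$, let $\CK$ be the closure of the set of classes of symplectic forms with first Chern class $-K$. An \textbf{exceptional class} is the class of an embedded sphere of square $-1$ that is symplectic for such a form. Distinct exceptional classes have nonnegative intersection number. When $b_2\geq 3$, Li and Liu \cite{LL} showed that
\begin{equation}\label{liliu}
\CK=\{A\mid A^2\geq 0\text{ and }A\cdot E\geq 0\text{ for all exceptional classes }E\}.
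\end{equation}
On a blowup of $S^2\times S^2$ we write classes as $(a,b;m_1,m_2,\ldots)$, with square $2ab-\sum m_i^2$. The cone $\CK$ is preserved by permuting the $m_i$, by exchanging $a$ and $b$, and by the Cremona move
\begin{equation}\label{cremona}
(a,b;m_1,m_2,m_3,\ldots)\mapsto(a,\,a+b-m_1-m_2;\,a-m_1,\,a-m_2,\,m_3,\ldots).
\end{equation}
Entries $m_i=0$ may be inserted or deleted.

For $x,y>0$ with rational ratio, the \textbf{weight sequence} $\WW(x,y)$ lists the sides of the squares removed from an $x$-by-$y$ rectangle by the Euclidean algorithm. Let $W(x,y)$ be the combination of the exceptional divisors of a further blowup that has these coefficients. For a class $\Omega\in\CK$ with $\Omega^2>0$, put
\[ c_\Omega(\alpha)=\inf\{\lambda>0\mid \lambda\Omega-W(1,\alpha)\in\CK\}\]
for rational $\alpha\geq1$, and extend by continuity. Then $C_\beta=c_\Omega$ for $\Omega=(\beta,1)$ on $S^2\times S^2$ \cite[Proposition 1.1]{U}.

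More generally, let $\Delta\subset\R^2_{\geq0}$ be a convex polygon with edges of rational slope that contains a neighborhood of the origin in $\R^2_{\geq0}$. Its preimage $X_\Delta\subset \C^2$ under the moment map is a \textbf{convex toric domain of finite type}. It is \textbf{rational} if a multiple of $\Delta$ is a lattice polygon. By \cite[Theorem 2.1]{CG}, the ellipsoid embedding function of $X_\Delta$ is $c_\Omega$, where $\Omega$ is the class that $\Delta$ defines on a smooth toric surface whose fan refines the normal fan of $\Delta$.

In these cases $c_\Omega$ is continuous and nondecreasing, and $c_\Omega(\alpha)/\alpha$ is nonincreasing. It is bounded below by the volume bound $V(\alpha)=\sqrt{\alpha/\Omega^2}$. We say that it has an \textbf{infinite staircase} if it has infinitely many nonsmooth points. Otherwise $[1,\infty)$ is a finite union of intervals on each of which $c_\Omega$ is affine or equal to $V$; see \cite[Proposition 2.1]{CHMP}. This agrees with the definition in \cite{U}. We also need the line
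\[ \Lambda(\alpha)=\frac{1+\alpha}{-K\cdot\Omega}.\]
The accumulation point theorem \cite[Theorem 1.13]{CHMP} says the following:
\begin{equation}\label{accthm}
\parbox{0.85\textwidth}{if $c_\Omega$ has an infinite staircase, then its nonsmooth points accumulate only at the solution $\alpha_0\geq1$ of $\Lambda(\alpha_0)=V(\alpha_0)$, and $c_\Omega(\alpha_0)=V(\alpha_0)$.}
\end{equation}
For the polydisk we have $V(\alpha)=\sqrt{\alpha/(2\beta)}$ and $\Lambda(\alpha)=\frac{1+\alpha}{2(1+\beta)}$, and $\alpha_0$ is
\[ \acc(\beta)=\frac{\beta+1+\sqrt{\beta^2+1}}{\beta+1-\sqrt{\beta^2+1}}.\]
Here $\Lambda<V$ on $[1,\acc(\beta))$, and $\Lambda>V$ on $(\acc(\beta),\infty)$.

\begin{dfn}
A vector $E=(a,b,p,q)$ of nonnegative integers, with $p\geq q$ coprime, is \textbf{quasi-perfect} if $p+q=2(a+b)$ and $pq=2ab+1$. It is \textbf{perfect} if in addition $(a,b;\WW(p,q))$ is an exceptional class. Its \textbf{center} is $z(E)=p/q$, and its obstruction is
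\[ \Gamma_{\alpha,\beta}(E)=\frac{\min(p,q\alpha)}{a+\beta b}.\]
\end{dfn}

Note that $p$ and $q$ are both odd. We write $\sigma=1+\sqrt2$, and we define the Pell numbers $P_m$ and their half-companions $H_m$ by $\sigma^m=H_m+P_m\sqrt2$.

\subsection{The capacity function below the accumulation point}

On the space of real vectors $(a,b,p,q)$ with $p+q=2(a+b)$, put $t=2(a-b)$. Then $(p,q,t)$ are coordinates, and Usher's Brahmagupta move is the linear map
\[ S(p,q,t)=(6p-q,\,p,\,t).\]
Following \cite{MMW}, the \textbf{left} and \textbf{right mutations} of three such vectors $(\lambda,\mu,\rho)$ are
\begin{equation}\label{mut}
(\lambda,\ t_\lambda\mu-\rho,\ \mu)\qquad\text{and}\qquad(\mu,\ t_\rho\mu-\lambda,\ \rho).
\end{equation}
Put $E_*=(1,0,1,1)$ and $E_n=(n,1,2n+1,1)$. For $n\geq2$, start from $(E_n,\,2nE_n-E_*,\,E_{n+1})$ and apply all finite sequences of mutations. We call the results \textbf{tree triples}, and let $\TT_n$ be the set of their middle entries. Finally, let
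\[ \TT=\bigcup_{k\geq0}S^k\Big(\{E_*,E_1,E_2,\ldots\}\cup\bigcup_{n\geq2}\TT_n\Big),\qquad G_\beta(\alpha)=\sup_{E\in\TT}\Gamma_{\alpha,\beta}(E).\]

\begin{theorem}\label{formula}
For all $\alpha,\beta\geq1$ we have $\max\{C_\beta(\alpha),\Lambda(\alpha)\}=\max\{G_\beta(\alpha),\Lambda(\alpha)\}$. In particular,
\[ C_\beta(\alpha)=G_\beta(\alpha)\qquad\text{for all }\beta\geq1\text{ and all }\alpha\in[1,\acc(\beta)].\]
\end{theorem}

On $[5,6]$ the class $(2,2;2,1,1,1,1,1)$ gives $C_\beta\geq\Lambda$. So the theorem also shows that $C_\beta=\max\{G_\beta,\Lambda\}$ on $[1,6]$ for every $\beta$. We do not determine $C_\beta(\alpha)$ where it lies below $\Lambda(\alpha)$. Classes that are not perfect matter there, already for $\beta=1$ \cite{FM}.

For Usher's parameters we can say exactly which classes are needed. He defines two sequences of classes $A^{(k)}_{i,n}$ and $\hat A^{(k)}_{i,n}$, recalled in Section \ref{usherconj}. The next statement is \cite[Conjecture 4.23]{U}.

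\begin{cor}\label{conj}
Let $n\geq2$, $k\geq0$ and $\beta=L_{n,k}$. On the interval $[z(A^{(k)}_{0,n}),\acc(\beta)]$, the function $C_\beta$ is the supremum of the obstructions $\Gamma_{\cdot,\beta}(A^{(k)}_{i,n})$ and $\Gamma_{\cdot,\beta}(\hat A^{(k)}_{i,n})$ over $i\geq0$.
\end{cor}

\subsection{All of the infinite staircases}

For $E=(a,b,p,q)\in\TT$ with $a-b\geq2$, let $J_E$ be the set of $\beta\geq1$ such that
\[ a+\beta b<\min\Big\{p\big(\beta+1-\sqrt{\beta^2+1}\big),\ q\big(\beta+1+\sqrt{\beta^2+1}\big)\Big\}.\]
For example, $J_{E_3}=\big(\sqrt3,\frac{24+7\sqrt3}{13}\big)$. Put
\[ \mathcal K=[1,\infty)\setminus\bigcup_EJ_E,\qquad \beta_k=\frac{H_{2k+1}+1}{H_{2k+1}-1}\quad(k\geq1),\]
so that $\beta_1=\frac43$, $\beta_2=\frac{21}{20}$, and so on.

\begin{theorem}\label{stairmain}
The $J_E$ are bounded open intervals with disjoint closures. The closed set $\mathcal K$ has no interior and no isolated points, and it contains every $\beta_k$. For $\beta\geq1$ the following are equivalent:
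\begin{itemize}
\item[(i)] $C_\beta$ has an infinite staircase;
\item[(ii)] $\beta\in\mathcal K\setminus\{\beta_1,\beta_2,\ldots\}$;
\item[(iii)] $\acc(\beta)$ is irrational and $C_\beta(\acc(\beta))=V(\acc(\beta))$.
\end{itemize}
\end{theorem}

Thus uncountably many polydisks have infinite staircases. Usher's $L_{n,k}$ is the left endpoint of $J_E$ for $E=S^kE_{n+1}$. At the right endpoint of any $J_E$, the steps accumulate only from the right.

The left endpoint of $J_E$ for $E=2(n+1)E_{n+1}-E_*$, with $n\geq2$, solves $(2n+1)\sqrt{\beta^2+1}=\beta+2n(n+1)$. It equals
\[\frac12+\frac{(2n+1)\sqrt{n(n^3+2n^2-1)}}{2n(n+1)},\]
so Theorem \ref{stairmain} also gives part (i) of \cite[Conjecture 1.1.2]{FHM}.

\subsection{Other convex toric domains}

The values $\beta_k$ are excluded by a general result.

\begin{theorem}\label{general}
Let $X_\Delta$ be a convex toric domain of finite type whose ellipsoid embedding function has an infinite staircase.
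\begin{itemize}
\item[(i)] The accumulation point is irrational.
\item[(ii)] If $X_\Delta$ is rational, then $\Delta$ is a reflexive polygon up to scaling and translation.
\end{itemize}
\end{theorem}

Part (ii) is \cite[Conjecture 1.23]{CHMP}. It was known for ellipsoids \cite{CG2} and for one-point blowups of $\C P^2$ \cite{MPW}. Since the reflexive polygons are treated in \cite{CHMP}, it completes the classification in the rational case. In particular, $C_\beta$ has no infinite staircase for rational $\beta>1$. Part (i) confirms an expectation stated in \cite[Remark 1.2.2]{MPW}, and special cases of it are proved in \cite{BHM,CG2,CHMP,MPW}.

\subsection{Organization of the paper}

Section \ref{tools} proves the nefness criterion on which everything else depends. It is a variant of the description of the nef cone of a generic anticanonical pair in \cite{GHK,Fr}. Weighted blowups at the node of an anticanonical curve have been used for related problems in \cite{DHKRS,MSi1,MSi2}; see also \cite{Ev} for the passage from nef classes to ellipsoids.

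Section \ref{perfsect} identifies $\TT$ with the set of perfect classes having $a\geq b$, and proves Theorem \ref{formula} and Corollary \ref{conj}. The coordinates $(p,q,t)$ and the mutations come from \cite{MM,MMW}, and were carried over to polydisks in \cite{FHM,MPW}. Magill \cite{M1} proved that the resulting classes are perfect, and reports there that McDuff and Siegel will show in forthcoming work that there are no others. We therefore claim no priority for Proposition \ref{classif}. We include a direct proof, in the spirit of \cite{DLP}, because we need both directions.

Section \ref{nostair} proves Theorem \ref{general}, and is independent of Section \ref{perfsect}. Section \ref{findsect} proves Theorem \ref{stairmain}.

\section{Some tools}\label{tools}

\subsection{Corner blowups}

Let $X$ be either $\PP^1\times\PP^1$, or the blowup of $\PP^2$ at a nonempty finite set of very general smooth points $o_i$ of a nodal cubic. Let $D\subset X$ be an irreducible nodal anticanonical curve; in the second case we take the strict transform of the cubic.

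Every other curve in $X$ meets $D$. In the first case this holds because $D$ is ample. In the second, a curve of degree $d>0$ and multiplicities $m_i$ that missed $D$ would give $\mathcal O_D(d)\cong\mathcal O_D(\sum m_io_i)$, which fails for very general points.

A \textbf{corner blowup} $Y\to X$ is a nonempty sequence of blowups, each at a node of the total transform of $D$. The reduced total transform, called the \textbf{boundary}, is an anticanonical cycle $D_0+\cdots+D_N$ of smooth rational curves. Here $D_0$ is the strict transform of $D$. Label the two branches of $D$ at its node by $(0,1)$ and $(1,0)$. When a node is blown up, give the new curve the sum of the two labels that meet there. Each $D_j$ with $j\geq1$ then has a coprime label $(p_j,q_j)$.

For such a label $(p,q)$, let $W_{p,q}$ be the combination of the exceptional classes of $Y\to X$ that has intersection number $-1$ with the curve labelled $(p,q)$, and $0$ with the other $D_j$, $j\geq1$. Its nonzero coefficients form the multiplicity sequence $\WW(p,q)$ of a $(p,q)$-cusp. The standard formulas for intersections of monomial branches give
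\begin{equation}\label{wdot}
W_{p,q}\cdot W_{p',q'}=-\min(pq',qp'),\qquad W_{p,q}\cdot D_0=p+q.
\end{equation}

For $\alpha=p/q\geq1$, let $Y_\alpha$ be the smallest corner blowup in which the label $(p,q)$ occurs, and let $D_N$ be the curve with this label. The labels of $Y_\alpha$ are the Stern--Brocot ancestors of $\alpha$, including $\alpha$ itself. We have $D_N^2=-1$, and $D_j^2\leq-2$ for $1\leq j<N$. If $y/x=\alpha$ then $W(x,y)=(x/q)W_{p,q}$. So for $\Omega\in H^2(X;\R)$ the class $A=\Omega-W(x,y)$ satisfies
\begin{equation}\label{bdry}
A\cdot D_0=-K\cdot\Omega-x-y,\qquad A\cdot D_N=x/q,\qquad A\cdot D_j=0\quad(1\leq j<N).
\end{equation}

A \textbf{$(p,q)$-curve} is a $(-1)$-curve in a corner blowup that is not in the boundary and meets the component labelled $(p,q)$. We consider only $p\geq q$. Such a curve meets the boundary once, away from the nodes, so it persists in all further corner blowups. Its class is $C-W_{p,q}$, where $C\in H^2(X;\Z)$ satisfies
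\begin{equation}\label{pqcurve}
C^2=pq-1,\qquad -K\cdot C=p+q.
\end{equation}
We also use $C$ as a name for the curve.

\begin{lemma}\label{negcurve}
An irreducible curve of negative square in $Y_\alpha$ is a boundary component, the pullback of a $(-1)$-curve of $X$, or a $(p_j,q_j)$-curve for some $j\geq1$.
\end{lemma}

\begin{proof}
A curve that is not in the boundary meets it, because its image meets $D$. So $K$ is negative on the curve. By adjunction it is then a $(-1)$-curve and meets the boundary exactly once. If it meets $D_0$, it is pulled back from $X$.
\end{proof}

\subsection{A criterion for nefness}

\begin{prop}\label{nef}
Let $\Omega\in H^2(X;\R)$, and let $0<x\leq y$ have rational ratio. Assume that
\begin{itemize}
\item[(i)] $-K\cdot\Omega\geq x+y$;
\item[(ii)] $\Omega$ is nonnegative on the $(-1)$-curves of $X$;
\item[(iii)] $\Omega\cdot C\geq\min(p_jx,q_jy)$ for every $(p_j,q_j)$-curve $C$ in $Y_{y/x}$.
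\end{itemize}
Then $A=\Omega-W(x,y)$ is nef on $Y_{y/x}$. In particular $A^2\geq0$ and $A\in\CK$.
\end{prop}

Nonnegativity of $A^2$ is a conclusion here and not a hypothesis. This will matter in Section \ref{irrat}.

\begin{proof}
By \eqref{wdot}, \eqref{bdry} and Lemma \ref{negcurve}, the class $A$ is nonnegative on all boundary components and all $(-1)$-curves. Suppose that it is not nef. Choose an ample class $H$, and let $s>0$ be least such that $A_s=A+sH$ is nef. Then $A_s$ is positive on all boundary components and $(-1)$-curves. By Kleiman's criterion it vanishes on a class $\zeta$ spanning an extremal ray of the closed cone of curves.

If $\zeta\cdot D_j<0$ for some $j$, then $D_j$ spans the ray, which is impossible. Hence $-K\cdot\zeta=\sum_j\zeta\cdot D_j\geq0$. If $-K\cdot\zeta>0$, then the cone theorem shows that a $(-1)$-curve spans the ray, since the Picard number is at least $3$. This is also impossible, so $\zeta\cdot D_j=0$ for all $j$.

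If $\zeta^2<0$, the ray is spanned by an irreducible curve \cite[Lemma II.4.12]{Ko}. That curve would miss the boundary, contrary to Lemma \ref{negcurve}. If $\zeta^2\geq0$, the Hodge index theorem makes $A_s$ proportional to $\zeta$, contrary to $A_s\cdot D_N>0$.

So $A$ is nef. Nef classes are limits of K\"ahler classes, and hence lie in $\CK$.
\end{proof}

\begin{cor}\label{bounds}
Let $\Omega$ be one of the classes of Section \ref{init}, regarded as a class on $X$. For a $(p,q)$-curve $C$ put $\Gamma_\alpha(C)=\min(p,q\alpha)/(\Omega\cdot C)$. Then $c_\Omega(\alpha)\geq\Gamma_\alpha(C)$ for all $\alpha$. If $\alpha$ is rational and $c_\Omega(\alpha)>\Lambda(\alpha)$, then equality holds for some $C$.
\end{cor}

\begin{proof}
At $\alpha=p/q$ the inequality follows by pairing with the exceptional class $C-W_{p,q}$. It extends to all $\alpha$ by the monotonicity of $c_\Omega(\alpha)$ and of $c_\Omega(\alpha)/\alpha$.

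For rational $\alpha$, let $\lambda$ be the maximum of $\Lambda(\alpha)$ and the $\Gamma_\alpha(C)$, where $C$ ranges over the $(p_j,q_j)$-curves in $Y_\alpha$. There are finitely many of these, because the numbers in \eqref{pqcurve} are bounded and, by the Hodge index theorem, only finitely many such $C$ have $\Omega\cdot C$ below any given bound; those with large $\Omega\cdot C$ have $\Gamma_\alpha(C)<\Lambda(\alpha)$ and may be discarded. Proposition \ref{nef}, applied to $\lambda\Omega$, gives $c_\Omega(\alpha)\leq\lambda$.
\end{proof}

\subsection{Perfect classes as curves}

Now let $X=\PP^1\times\PP^1$. Define a bilinear form on vectors $v=(a,b,p,q)$ with $p+q=2(a+b)$ by
\[ \chi(v,v')=pq'-ab'-ba'=\tfrac18\big(8pq'-(p+q)(p'+q')+tt'\big).\]
It is preserved by $S$, and it satisfies
\begin{equation}\label{chi}
\chi(v,v')-\chi(v',v)=pq'-qp',\qquad 8\chi(v,v)=t^2-(p^2-6pq+q^2).
\end{equation}
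A quasi-perfect $E$ has $\chi(E,E)=1$, and is determined by its center and the sign of $t$. Put $\tilde E=(a,b)-W_{p,q}$. On a common corner blowup, \eqref{wdot} gives
\begin{equation}\label{ee}
\tilde E\cdot\tilde E'=-\chi(E,E')\qquad\text{whenever }z(E)\leq z(E').
\end{equation}

\begin{lemma}\label{perfcurve}
Let $E=(a,b,p,q)$ be quasi-perfect.
\begin{itemize}
\item[(i)] $E$ is perfect if and only if $\tilde E$ is the class of a $(p,q)$-curve.
\item[(ii)] If $E\neq E'$ are perfect and $z(E)\leq z(E')$, then $\chi(E,E')\leq0$.
\item[(iii)] If $E$ is not perfect, there is a perfect $E'$ such that $\tilde E\cdot\tilde E'<0$, $p'+q'<p+q$, and $z(E')$ is an ancestor of $z(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
On $Y_{p/q}$ we have $\tilde E^2=K\cdot\tilde E=-1$, so $\tilde E$ is effective by Riemann--Roch. Some component of it has negative intersection with $\tilde E$, and hence negative square. Since $\tilde E$ is nonnegative on the boundary components, Lemma \ref{negcurve} shows that this component is a $(p',q')$-curve. Its class is $\tilde E'$ for a perfect $E'$.

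If $E$ is perfect, then the exceptional classes $\tilde E$ and $\tilde E'$ must be equal. This proves (i), and (ii) follows from \eqref{ee}. If $E$ is not perfect, then $E'\neq E$. Effectivity of $\tilde E-\tilde E'$ gives $a'\leq a$ and $b'\leq b$. Since $(a,b)$ determines $(p,q)$, one of these inequalities is strict.
\end{proof}

\section{Proof of Theorem \ref{formula}}\label{perfsect}

\subsection{Triples}

Call three integer vectors $(\lambda,\mu,\rho)$ a \textbf{triple} if each has $\chi(v,v)=1$ and
\[ \chi(\lambda,\mu)=\chi(\lambda,\rho)=\chi(\mu,\rho)=0,\quad \chi(\mu,\lambda)=t_\rho,\quad\chi(\rho,\mu)=t_\lambda,\quad\chi(\rho,\lambda)=\tau,\]
where $\tau=t_\lambda t_\rho-t_\mu$. By bilinearity, $S$ and both mutations send triples to triples. One checks that $(E_*,E_n,E_{n+1})$ is a triple. Its right mutation is the root of the tree $\TT_n$, so tree triples are triples.

The Gram matrix of a triple is unitriangular. So a triple is a basis, and every integer vector has an integral expansion
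\begin{equation}\label{expand}
v=m\mu-m_\lambda\lambda-m_\rho\rho,\qquad m_\lambda=-\chi(\lambda,v),\quad m_\rho=-\chi(v,\rho).
\end{equation}
The vector $Z=(1,-1,0,0)$ has $\chi(Z,v)=\chi(v,Z)=t(v)/2$. Pairing with each member of the triple verifies that
\begin{equation}\label{middle}
\tau\mu=t_\lambda\lambda+t_\rho\rho-2Z.
\end{equation}

In a tree triple, each of the functions $b$, $q$, $p-q$, $t$ is positive on all three entries, and is at least as large on $\mu$ as on $\lambda$ and $\rho$. For $q$ and $t$ the inequalities are strict. Moreover $t\geq4$ on every entry other than $E_2$, which has $t=2$. These statements hold for the roots and are inherited under \eqref{mut}. By \eqref{chi} it follows that $z(\lambda)<z(\mu)<z(\rho)$, and hence that $\tau>0$.

Repeated left mutation of the root of $\TT_2$ produces the vectors $E_3+j(4,3,12,2)$, whose centers decrease to $6$. So all members of all $\TT_n$ have center greater than $6$.

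The three numbers $t/2$ in $(E_*,E_n,E_{n+1})$ are pairwise coprime, and mutation preserves this. A common divisor of $p_\mu$ and $q_\mu$ is odd, and by \eqref{chi} it divides $t_\lambda$ and $t_\rho$. So it is $1$. Since $S$ preserves integrality and $\gcd(p,q)$, all members of $\TT$ are quasi-perfect.

\begin{lemma}\label{descent}
Let $(\lambda,\mu,\rho)$ be a tree triple. Let $v$ be an integer vector with $\chi(v,v)=1$, $t(v)\geq0$, $q(v)>0$, and
\[ \max\{z(\lambda),6\}<z(v)<z(\rho),\qquad\chi(\lambda,v)\leq0,\qquad\chi(v,\rho)\leq0.\]
Then $q$ and $p-q$ are at least as large on $v$ as on $\mu$.
\end{lemma}

\begin{proof}
By \eqref{chi} we have $t(v)>0$. Let $s>0$ be the largest number such that $w=v-s\mu$ has $t(w)\geq0$ and has $(p,q)$ in the closed sector $\max\{z(\lambda),6\}\,q\leq p\leq z(\rho)\,q$. We still have $\chi(\lambda,w)\leq0$ and $\chi(w,\rho)\leq0$. We claim that $\chi(w,w)\leq0$, that is, that $t^2\leq p^2-6pq+q^2$ at $w$.

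This is clear if $t(w)=0$. That case includes $p=q=0$, since then $8\chi(\lambda,w)=t_\lambda t(w)$. Otherwise $w$ lies over an edge of the sector, and we may rescale it.
\begin{itemize}
\item If $(p,q)=(p_\lambda,q_\lambda)$, then $0\geq8\chi(\lambda,w)=8+t_\lambda(t-t_\lambda)$. Hence $t^2\leq tt_\lambda\leq t_\lambda^2-8=p^2-6pq+q^2$.
\item If $(p,q)=(p_\rho,q_\rho)$, the same argument applies to $\chi(w,\rho)$.
\item If $(p,q)=(6,1)$, then $\lambda=E_2$ and $0\geq 8\chi(E_2,w)=2(t-1)$. Hence $t^2\leq1=p^2-6pq+q^2$.
\end{itemize}
This proves the claim.

Expanding $\chi(w,w)\leq0$ now gives $\chi(v,\mu)+\chi(\mu,v)>0$. In the notation of \eqref{expand}, this says that $2m>t_\rho m_\lambda+t_\lambda m_\rho$. So $m\geq m_\lambda+m_\rho+1$, with $m_\lambda,m_\rho\geq0$. The conclusion follows because $q$ and $p-q$ are largest on $\mu$.
\end{proof}

\subsection{The list of perfect classes}

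Put $z_0=\infty$, and $z_k=P_{2k+2}/P_{2k}$ for $k\geq1$. Thus $z_1=6$, the action of $S$ on $p/q$ sends $z_k$ to $z_{k+1}$, and $z_k\searrow\sigma^2$. No $z_k$ is a center, because its reduced numerator and denominator have opposite parity. For a quasi-perfect $E$, put
\begin{equation}\label{Pi}
\ep=a-b,\qquad \Pi=(a+b)+\frac{p-q}{\sqrt2}=(a+b)+\sqrt{(a+b)^2+\ep^2-2}.
\end{equation}
The move $S$ fixes $\ep$ and multiplies $\Pi$ by $\sigma^2$.

\begin{prop}\label{classif}
The perfect classes with $a\geq b$ are exactly the members of $\TT$.
\end{prop}

\begin{proof}
The classes $S^kE_*$ and $S^kE_n$ are perfect by \cite[Corollary 4.6]{U}. We show that the other members of $\TT$ are perfect by induction on the tree. Let $(\lambda,\mu,\rho)$ be the image under $S^k$ of a tree triple, with $\lambda$ and $\rho$ perfect, and suppose that $\mu$ is not perfect.

Take $E'$ as in Lemma \ref{perfcurve}(iii). We may assume that $t(E')\geq0$, since otherwise exchanging $a'$ and $b'$ only lowers $\tilde\mu\cdot\tilde E'$. Also $E'\neq\lambda,\rho$, since $\tilde\lambda$ and $\tilde\rho$ are orthogonal to $\tilde\mu$. If $z(E')\leq z(\lambda)$, then \eqref{middle} and Lemma \ref{perfcurve}(ii) give
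\[ \tau\chi(E',\mu)=t_\lambda\chi(E',\lambda)+t_\rho\chi(E',\rho)-t(E')\leq0.\]
This contradicts $\tilde\mu\cdot\tilde E'<0$. The case $z(E')\geq z(\rho)$ is symmetric. So $z(\lambda)<z(E')<z(\rho)$.

We also have $z(E')>z_{k+1}$. This needs proof only when $\lambda=S^kE_2$. In that case $z(\lambda)$ and $z_{k+1}$ are Farey neighbors, and $z(\mu)$ is larger than both. So no ancestor of $z(\mu)$ lies strictly between them.

Lemma \ref{descent} therefore applies to $S^{-k}E'$. The action of $S$ on $(q,p-q)$ has nonnegative entries, so we obtain $p'+q'\geq p_\mu+q_\mu$. This is a contradiction, and $\mu$ is perfect.

Conversely, let $E$ be perfect with $\ep\geq0$. If $\ep=1$ or $\ep=0$, then $\Pi$ is an element of $\Z[\sqrt2]$ with nonnegative coefficients and with norm $1$ or $2$, respectively. So $\Pi=\sigma^{2k}$ or $\Pi=\sqrt2\,\sigma^{2k+1}$ with $k\geq0$, and $E=S^kE_*$ or $E=S^kE_1$.

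If $\ep\geq2$, then $z(E)>\sigma^2$ by \eqref{chi}, so $z_{k+1}<z(E)<z_k$ for some $k$. Put $v=S^{-k}E$, so that $q(v)>0$ and $z(v)>6$. Suppose that $E\notin\TT$. Then $z(v)$ is not the center of any $E_n$ or of any member of a tree. Hence there is an infinite sequence of tree triples, each a mutation of the previous one, with $z(\lambda)<z(v)<z(\rho)$. By the first part of the proof and Lemma \ref{perfcurve}(ii), Lemma \ref{descent} applies to all of them. This is impossible, because $q_\mu\to\infty$ along the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Since $\beta\geq1$, a perfect class with $a<b$ gives no larger an obstruction than the class obtained by exchanging $a$ and $b$. So Corollary \ref{bounds}, Lemma \ref{perfcurve}(i) and Proposition \ref{classif} give $G_\beta\leq C_\beta$, and also the following:
\begin{equation}\label{attained}
\text{if $\alpha$ is rational and $C_\beta(\alpha)>\Lambda(\alpha)$, then $C_\beta(\alpha)=\Gamma_{\alpha,\beta}(E)$ for some $E\in\TT$.}
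\end{equation}
The function $G_\beta$ is continuous, since it is nondecreasing and $G_\beta(\alpha)/\alpha$ is nonincreasing. The first statement follows. The second follows because $C_\beta\geq V>\Lambda$ on $[1,\acc(\beta))$.
\end{proof}

\subsection{Usher's staircases}\label{usherconj}

Write $|v|=a+\beta b$ and $\theta(v)=a-\beta b$. Every triple obtained from some $(E_*,E_n,E_{n+1})$ by mutations and powers of $S$ satisfies
\begin{equation}\label{cross}
p_\mu|\lambda|-p_\lambda|\mu|=\theta(\rho),\qquad q_\mu|\rho|-q_\rho|\mu|=\theta(\lambda).
\end{equation}
Indeed, in the coordinates $(a,b,p)$ such a triple has determinant $1$. The vector $(-b_\rho,-a_\rho,q_\rho)$ has dot products $0,0,1$ with $\lambda,\mu,\rho$, so it is the cross product $\lambda\times\mu$. This gives the first identity. For the second, use the coordinates $(a,b,q)$, in which the determinant is $-1$ and $\mu\times\rho=(b_\lambda,a_\lambda,-p_\lambda)$.

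Fix $n\geq2$ and $k\geq0$, and put $r=\sqrt{n^2-1}$ and $\omega=n+r$. Usher's classes $A_i=A^{(k)}_{i,n}$ are given by
\[ A_0=S^kE_*,\qquad A_1=S^kE_n,\qquad A_{i+2}=2nA_{i+1}-A_i,\]
and $\beta=L_{n,k}$ is the limit of their ratios $a/b$. The triples $(A_i,A_{i+1},S^kE_{n+1})$ are successive right mutations. Their left mutations are $(A_i,\hat A_i,A_{i+1})$, where
\[ \hat A_i=t(A_i)A_{i+1}-S^kE_{n+1}.\]
These are the classes $\hat A^{(k)}_{i,n}$, as one sees by substituting the closed formulas of \cite[Sections 4.3 and 4.6]{U}. They all lie in $\TT$, and $\hat A_0=S^kE_{n-1}$. We use the following facts from \cite[Sections 4.3--4.5]{U}:
\begin{gather*}
\theta(A_i)=\theta(A_0)\omega^{-i}>0,\qquad t(A_i)=\frac{(r-1)\omega^i+(r+1)\omega^{-i}}{r},\\
\frac{\beta-1}{\beta+1}=\frac{r-1}{(r+1)H_{2k}+2nP_{2k}},\qquad C_\beta(z(A_i))=\Gamma_{z(A_i),\beta}(A_i),\qquad z(A_i)\nearrow\acc(\beta).
\end{gather*}

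\begin{proof}[Proof of Corollary \ref{conj}]
We first show that $\theta(\hat A_i)<0$ for all $i$. By the formulas above, $\theta(\hat A_i)$ decreases with $i$. For $i=0$ the required inequality is
\[ \frac{n-2}{nH_{2k}+2(n-1)P_{2k}}<\frac{r-1}{(r+1)H_{2k}+2nP_{2k}}.\]
It follows from $(n-2)(r+1)<n(r-1)$ and $n(n-2)<(n-1)(r-1)$.

By Theorem \ref{formula}, it is enough to show that on $[z(A_i),z(A_{i+1})]$ the obstruction of any $E\in\TT$ is at most that of $A_i$, $\hat A_i$ or $A_{i+1}$. If $z(E)\leq z(A_i)$, then the obstruction of $E$ is constant on this interval and is at most $C_\beta(z(A_i))$. So it is at most that of $A_i$. Similarly, if $z(E)\geq z(A_{i+1})$, it is at most that of $A_{i+1}$.

Suppose that $z(A_i)<z(E)<z(\hat A_i)$. Expand $E$ as in \eqref{expand}, using the left mutation $(\lambda,\mu,\rho)=(A_i,\mu,\hat A_i)$ of $(A_i,\hat A_i,A_{i+1})$. Then $m_\lambda,m_\rho\geq0$ by Lemma \ref{perfcurve}(ii). Also $m>0$, because $t_\lambda,\tau>0$ and
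\[ 0<\chi(\rho,E)-\chi(E,\rho)=mt_\lambda-m_\lambda\tau.\]
The linear function $f(v)=p(v)|\lambda|-p_\lambda|v|$ vanishes on $\lambda$. By \eqref{cross}, we have $f(\rho)=\theta(A_{i+1})>0$ and $f(\mu)=\theta(\hat A_i)<0$. Hence $f(E)<0$. So the horizontal part of the obstruction of $E$ is lower than that of $A_i$. Since $z(E)>z(A_i)$, the whole obstruction is lower.

If $z(\hat A_i)<z(E)<z(A_{i+1})$, use the right mutation $(\hat A_i,\mu,A_{i+1})$ and the function $q(v)|\rho|-q_\rho|v|$. It is zero on $\rho$, positive on $\lambda$, and negative on $\mu$. As before it is negative on $E$, so the obstruction of $E$ is lower than that of $A_{i+1}$.
\end{proof}

\section{Ruling out staircases}\label{nostair}

In this section we prove Theorem \ref{general}. Let $X'$ be the minimal resolution of the toric surface of $\Delta$, and let $\Omega$ be the nef class defined by $\Delta$. If $X'=\PP^2$, then $X_\Delta$ is a ball and the theorem holds by \cite{MS}. Otherwise $X'$ is deformation equivalent to one of the surfaces $X$ of Section \ref{tools}, and we transfer $\Omega$ to $X$.

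The class $\Omega$ is positive on every exceptional class of $X'$. Indeed, such a class is effective and has $K$-degree $-1$, whereas every curve of $X'$ orthogonal to $\Omega$ has nonnegative $K$-degree. Write $c=c_\Omega$. By \eqref{accthm}, we may assume that
\[ c(\alpha_0)=V(\alpha_0)=\Lambda(\alpha_0).\]

\subsection{Irrational accumulation points}\label{irrat}

\begin{prop}\label{monotone}
If $X_\Delta$ is rational and $\alpha_0$ is irrational, then $\Omega$ is a multiple of $-K$.
\end{prop}

\begin{proof}
Scale $\Omega$ so that $\Omega^2=-K\cdot\Omega=d$. It is then a rational class. Define $x\leq y$ by $x+y=xy=d$. Then $y/x=\alpha_0$ and $c(\alpha_0)=1/x$, and both $x$ and $y$ are irrational. The rational class $\Theta=-K-\Omega$ is orthogonal to $\Omega$. Suppose that $\Theta\neq0$, so that $\Theta^2<0$.

For a $(p,q)$-curve $C$, put
\[ n=\Omega\cdot C,\qquad \ell=\Theta\cdot C=p+q-n,\qquad \delta=n-\min(px,qy).\]
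Corollary \ref{bounds} gives $\delta\geq0$, and irrationality gives $\delta>0$. We claim that there is $\eta>0$ with $\delta\geq\eta\ell$ for all such curves.

We may assume that $\ell>0$. By rationality, $\ell\geq\ell_0$ for some fixed $\ell_0>0$. Since $C^2=pq-1\geq0$, the Hodge index theorem gives $dpq\leq n^2+d$ and $\ell\leq c_1n$, where $c_1=\sqrt{-\Theta^2/d}$. Since $1/x+1/y=1$, the number $p+q=n+\ell$ is a weighted average of $px$ and $qy$. Therefore
\[ (n-\delta)(n+\ell)\leq(px)(qy)\leq n^2+d,\qquad\text{and so}\qquad \ell\leq(1+c_1)\delta+\frac dn.\]
If $n\geq2d/\ell_0$, this gives $\delta\geq\ell/(2+2c_1)$. If $n<2d/\ell_0$, there are only finitely many possibilities for $(n,p,q)$, and each has $\delta>0$. This proves the claim.

A $(-1)$-curve $C$ of $X$ has $\Theta\cdot C=1-\Omega\cdot C<1$, and its $\Omega$-degree is bounded below by a positive constant. So after decreasing $\eta$, the class $\Omega'=\Omega-\eta\Theta$ is nonnegative on these curves. By the claim, $\Omega'\cdot C\geq\min(px,qy)$ for every $(p,q)$-curve. Finally, $-K\cdot\Omega'=d-\eta\Theta^2>x+y$.

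Proposition \ref{nef} therefore applies to $\Omega'$ and any $x'\leq y'$ of rational ratio with $x'\leq x$ and $y'\leq y$. It gives $\Omega'^2\geq x'y'$. In the limit we get $\Omega'^2\geq d$. But $\Omega'^2=d+\eta^2\Theta^2<d$.
\end{proof}

If $\Omega=-K$ on the smooth toric surface $X'$, then $\Delta$ is a translate of a lattice polygon whose edges all have lattice distance $1$ from the origin. So $\Delta$ is reflexive. Theorem \ref{general} is thus a consequence of \eqref{accthm}, Proposition \ref{monotone} and the following.

\begin{prop}\label{rational}
If $\alpha_0$ is rational, then $c$ is affine on an interval with left endpoint $\alpha_0$. If $\alpha_0>1$, it is also constant on an interval with right endpoint $\alpha_0$.
\end{prop}

The rest of the section proves this. We do not assume that $X_\Delta$ is rational.

\subsection{A ruling at a rational accumulation point}

Write $\alpha_0=p/q$ and $Y=Y_{p/q}$. By Corollary \ref{bounds} and Proposition \ref{nef}, the class $A=c(\alpha_0)\Omega-W(1,\alpha_0)$ is nef on $Y$. It has square zero, and by \eqref{bdry} it is orthogonal to $D_0,\ldots,D_{N-1}$ and has $K\cdot A<0$.

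Such a class is a multiple of the fiber class $F$ of a ruling $Y\to\PP^1$. Indeed, $A$ lies in the face of the closed cone of curves on which $A$ vanishes, so that face contains a $K$-negative extremal ray. If a $(-1)$-curve spans this ray, contract it and repeat. The process ends on a ruled surface with $A$ orthogonal, and hence proportional, to the fiber.

We have $F\cdot D_N=-K\cdot F=2$. So after scaling $\Omega$,
\[ F=\Omega-2W_{p,q},\qquad\Omega^2=4pq,\qquad-K\cdot\Omega=2(p+q).\]
The curves $D_0,\ldots,D_{N-1}$ lie in a single fiber $\Phi$. Let $\kappa_j$ be the multiplicity of $D_j$ in $\Phi$. The $D_j$ with $1\leq j<N$ form a \textbf{left chain}, where $p_j/q_j<p/q$, and a \textbf{right chain}, where $p_j/q_j>p/q$. Each chain joins $D_0$ to $D_N$, and may be empty. Since $F\cdot D_N=2$, the neighbors of $D_N$ in the boundary have multiplicity $1$, and no other component of $\Phi$ meets $D_N$.

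Call the other components of $\Phi$ \textbf{twigs}. By Lemma \ref{negcurve} they are $(-1)$-curves. None is pulled back from $X$, since $F\cdot C=\Omega\cdot C>0$ for such a curve. So each twig is a $(p_j,q_j)$-curve with $1\leq j<N$. Two twigs cannot meet, since they would then make up the whole fiber. Hence a twig on $D_j$ has multiplicity $\kappa_j$.

Intersect $\Phi$ with the divisor $\sum p_jD_j$ on the left chain, and with $\sum q_jD_j$ on the right chain. The labels of the two neighbors of $D_j$ add up to $-D_j^2\,(p_j,q_j)$, so we obtain
\begin{equation}\label{wronsk}
\kappa_0=p-\sum_{\text{left twigs}}\kappa_jp_j=q-\sum_{\text{right twigs}}\kappa_jq_j.
\end{equation}

A twig $C$ is orthogonal to $F$, which means that $\Gamma_{\alpha_0}(C)=c(\alpha_0)$. If $p>q$, then \eqref{wronsk} provides a left twig. By monotonicity, $c$ is constant on $[p_j/q_j,\alpha_0]$. This proves the second part of Proposition \ref{rational}.

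If there is a right twig, then $c(\alpha)/\alpha$ is constant on $[\alpha_0,p_j/q_j]$, and the first part holds as well. From now on we assume that there is no right twig, so that $\kappa_0=q$.

\subsection{Moving to the right}

Let $D_+$ be the neighbor of $D_N$ on the right, with label $(p',q')$, so that $p'q-pq'=1$. When $q=1$, this means $D_+=D_0$ and $(p',q')=(1,0)$, and we put $W_{1,0}=0$. For rational $T\geq1$, let $(y,x)=T(p,q)+(p',q')$. Then $y/x\searrow\alpha_0$ as $T\to\infty$. The surface $Y_{y/x}$ is a blowup of $Y$, and
\[ (\nu+T/2)\Omega-W(x,y)=B+\tfrac T2F-W(1,T),\qquad\text{where }B=\nu\Omega-W_{p',q'}.\]
Here $W(1,T)$ is supported on the new exceptional classes. Call this class $A_T$.

Contract the singular fibers of $Y$ to smooth ones, and let $f_1,\ldots,f_s$ be the total transforms of the contracted curves. Extend this list by the new exceptional classes. The classes orthogonal to $F$ are spanned by $F$ and the $f_i$. So the exceptional classes orthogonal to $F$ are the $f_i$ and the $F-f_i$.

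The largest entry of $\WW(1,T)$ is $1$. Hence $A_T$ is nonnegative on all of these classes if and only if $B\cdot F\geq1$ and $B$ is nonnegative on the exceptional classes of $Y$ orthogonal to $F$. These conditions do not involve $T$. Let $\nu$ be the least number satisfying them. Then $xc(y/x)\geq\nu+T/2$. We will show that $A_T\in\CK$ for large $T$. Then equality holds, and since $1$ and $T$ are linear functions of $(x,y)$, it follows that $c$ is affine just to the right of $\alpha_0$.

Put $\phi=B\cdot F=4pq\nu-2pq'$, so that $A_T^2=B^2+T(\phi-1)$. By \eqref{liliu}, it remains to show that $A_T^2\geq0$, and that $A_T\cdot E\geq0$ for exceptional classes $E$ with $n=F\cdot E\geq1$. The class $\phi E-nA_T$ is orthogonal to $F$, so its square is at most zero. That is,
\[ 2\phi n\,A_T\cdot E\geq n^2A_T^2-\phi^2.\]
If $\phi>1$, this finishes the proof for large $T$. So assume that $\phi=1$. Then $\nu=(2pq'+1)/(4pq)$, and $A_T^2=B^2=1/(4pq)$.

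\begin{lemma}
Under these assumptions, $q=1$.
\end{lemma}

\begin{proof}
Suppose that $q>1$. Then $B\cdot D_+=1$, and $B$ is orthogonal to the other curves in the two chains. A twig $C$ on $D_j$ has $\Omega\cdot C=2qp_j$, so its $B$-degree is $2\nu qp_j-q'p_j=p_j/(2p)>0$. At least one twig exists.

Since $D_+$ has multiplicity $1$, we can contract $\Phi$ onto $D_+$ by successively blowing down $(-1)$-curves. The curves of the right chain have square at most $-2$ and carry no twigs. So none of them is contracted before $D_0$, and the multiplicities increase strictly along the right chain from $D_+$ to $D_0$.

At the moment when $D_0$ is to be contracted, its multiplicity $q$ is the sum of the multiplicities of its neighbors. So it has a neighbor outside the right chain. Thus the connected curve formed by the left chain and the twigs has not been completely contracted. Each twig either survives, or has been contracted to a point on a surviving component of this curve.

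Let $f$ be the total transform of $D_0$ at that moment. It is an exceptional class orthogonal to $F$. The divisor $\Phi-qf$ is the pullback of the rest of the fiber. It therefore contains $D_+$ and every twig, and it does not contain $D_0$. Hence $B\cdot(\Phi-qf)>1=B\cdot\Phi$. This gives $B\cdot f<0$, contrary to the choice of $\nu$.
\end{proof}

\subsection{Integer accumulation points}

Now $q=1$ and $B=\Omega/(4p)$. Put $x_i=A_T\cdot f_i$. For the new exceptional classes these numbers form $\WW(1,T)$. We next compute the other $x_i$.

If a class $Q$ has $Q\cdot F=n$ and $Q\cdot f_i=m_i$, then pushing it forward to a Hirzebruch surface shows that
\begin{equation}\label{adj}
\sum_im_i(n-m_i)=2n^2+Q^2+nK\cdot Q.
\end{equation}
Applied to $B$ on $Y$, this gives $\sum_{i\leq s}x_i(1-x_i)=\frac32-\frac1{4p}$. A singular fiber other than $\Phi$ consists of two $(p,1)$-curves, each of $\Omega$-degree $2p$. So it contributes one $x_i$, equal to $\frac12$.

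If $p=1$, then $\Phi$ is irreducible. If $p\geq2$, the left chain consists of $(-2)$-curves $D_j$ with labels $(j,1)$ for $1\leq j\leq p-1$. Let $j$ be the largest index such that $D_j$ carries a twig. Then $\kappa_i=p-i$ for $i\geq j$, and \eqref{wronsk} gives $j(p-j)\leq p-1$. Hence $j=1$ or $j=p-1$, and there is only one twig. Contract the twig, and then the left chain starting from $D_j$. This gives $p$ classes $f_i$, each with $x_i=j/(2p)$.

The value of $\sum x_i(1-x_i)$ now determines the number of other singular fibers. Writing $x^{\times m}$ for $m$ copies of $x$, the list $(x_1,\ldots,x_s)$ is
\[ \text{(I)}\quad\big(\tfrac1{2p}\big)^{\times p},\ \big(\tfrac12\big)^{\times4}\quad(p\geq1),\qquad\text{or}\qquad\text{(II)}\quad\big(\tfrac12-\tfrac1{2p}\big)^{\times p},\ \big(\tfrac12\big)^{\times(6-p)}\quad(3\leq p\leq6).\]

Let $E$ be exceptional with $n=F\cdot E\geq1$. Put $m_i=E\cdot f_i$, so that $0\leq m_i\leq n$, and put $w_i=m_i-nx_i$. The class $E-nA_T$ is orthogonal to $F$ and has square $-\sum w_i^2$. Hence
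\begin{equation}\label{error}
2n\,A_T\cdot E=\sum_iw_i^2+n^2A_T^2-1.
\end{equation}
We must therefore show that $\sum w_i^2+\frac{n^2}{4p}\geq1$. We may assume that $n^2<4p$.

\emph{Case} (I). If $n$ is odd, the four entries $\frac12$ contribute at least $1$ to $\sum w_i^2$. If $n$ is even, then $2\leq n\leq p$. Suppose first that $m_i\neq0$ for one of the $p$ entries $\frac1{2p}$. These entries then contribute at least $1-\frac np+\frac{n^2}{4p}$. This suffices, because $\frac{n^2}{2p}\geq\frac np$.

Suppose instead that these $m_i$ all vanish. Let $A'$ be the class with $A'\cdot F=1$ and $A'^2=0$ that is orthogonal to these $p$ classes $f_i$ and agrees with $A_T$ on the others. Identity \eqref{error} holds for $A'$ as well. So it suffices to show that $A'\in\CK$, since then the remaining $w_i^2$ add up to at least $1$.

We may replace $f_i$ by $F-f_i$ for one entry $\frac12$, so we may assume that the Hirzebruch surface is even. Then $A'=M(1,T)$, where
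\[ M(x,y)=\Big(x,\tfrac{x+y}2;\ \big(\tfrac x2\big)^{\times4},\ \WW(x,y)\Big).\]
If $y\geq x$, the move \eqref{cremona} applied to the entries $x$ and $x/2$ turns $M(x,y)$ into $M(x,y-x)$. Exchanging the first two coordinates, applying \eqref{cremona} to the four entries $x/2$ in pairs, and exchanging back turns $M(x,y)$ into $M(y,x)$. By the Euclidean algorithm we reach a class $M(0,z)=(0,z/2)$, which lies in $\CK$.

\emph{Case} (II). Here $n\leq4$. For $n\in\{1,3\}$, the six entries in (II) contribute at least
\[\sum_{i\leq6}\big(\tfrac12-n(\tfrac12-x_i)\big)^2=\tfrac32-\tfrac n2+\tfrac{n^2}{4p}.\]
This settles $n=1$. For $n=4$ we have $p\geq5$, and the six entries contribute at least $4/p$. Together with $\frac{n^2}{4p}=\frac4p$, this suffices.

For $n=2$, equation \eqref{adj} says that exactly five of all the $m_i$ equal $1$. So one of the six entries has $m_i\neq1$. The six entries then contribute at least $(1-\frac1p)^2+\frac{p-1}{p^2}=1-\frac1p$, which suffices.

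For $n=3$, equation \eqref{adj} says that exactly seven of all the $m_i$ lie in $\{1,2\}$. If one of the six entries has $m_i\in\{0,3\}$, then $w_i^2\geq1$ and we are done. Otherwise exactly one entry $x_j$ of $\WW(1,T)$ has $m_j\in\{1,2\}$. Put $h_i=\min(x_i,1-x_i)$ for the entries of $\WW(1,T)$. The largest $h_i$ occurs at least twice: if $T$ is not an integer, the first two entries smaller than $1$ are either equal or add up to $1$. So there is $i\neq j$ with $h_i\geq h_j$, and
\[ w_j^2+w_i^2\geq(1-3h_j)^2+9h_j^2\geq\tfrac12.\]
The total is then at least $\frac9{4p}+\frac12+\frac9{4p}>1$.

This completes the proofs of Proposition \ref{rational} and Theorem \ref{general}.\qed

\section{Finding all of the staircases}\label{findsect}

\subsection{The intervals $J_E$}

We return to the polydisk. For real $u$, put
\[ v(u)=\Big(1+2u-u^2,\ \ 1-2u-u^2,\ \ \sqrt2\,(\sigma-u^2/\sigma),\ \ \sqrt2\,(1/\sigma-\sigma u^2)\Big).\]
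Then $t(v(u))=8u$ and
\begin{equation}\label{uu}
\chi(v(u),v(u'))+\chi(v(u'),v(u))=-8(u-u')^2.
\end{equation}
The ratio $\beta$ of the first two entries of $v(u)$ defines an increasing bijection $[0,1/\sigma)\to[1,\infty)$, and we use $u$ as a coordinate for $\beta$. Since $\chi(v(u),v(u))=0$, the center of $v(u)$ is $\acc(\beta)$. The value $u=\sigma^{-2k-1}$ corresponds to $\beta=\beta_k$, and $\acc(\beta_k)=z_k$.

Let $E\in\TT$. Directly from the definitions, $p/(a+\beta b)-V(\acc(\beta))$ has the sign of $\chi(E,v(u))$. Likewise $q\acc(\beta)/(a+\beta b)-V(\acc(\beta))$ has the sign of $\chi(v(u),E)$. With $\ep$ and $\Pi$ as in \eqref{Pi}, and $r^2=2\ep^2-2$, one computes
\begin{equation}\label{roots}
\sigma\Pi\,\chi(E,v(u))=r^2-(\sigma\Pi u-\ep)^2,\qquad\frac\Pi\sigma\,\chi(v(u),E)=\Big(\frac{\Pi u}\sigma+\ep\Big)^2-r^2.
\end{equation}
If $\ep\leq1$, the first expression is never positive. If $\ep\geq2$, then $\ep<r<\sqrt2\,\ep$. Moreover $b\geq1$, so \eqref{Pi} gives
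\begin{equation}\label{Pibound}
\Pi\geq\sigma(\ep+\sqrt2)>r+\ep.
\end{equation}
In this case, for $u\geq0$, both expressions in \eqref{roots} are positive exactly when $u_-(E)<u<u_+(E)$, where
\[ u_-(E)=\frac{\sigma(r-\ep)}\Pi,\qquad u_+(E)=\frac{r+\ep}{\sigma\Pi}.\]
We have $0<u_-<u_+<1/\sigma$, and this interval is $J_E$. Theorem \ref{formula} now shows that
\begin{equation}\label{unblocked}
\beta\in\mathcal K\iff C_\beta(\acc(\beta))=V(\acc(\beta)).
\end{equation}

Let $E\in\TT$ have $\ep\geq2$. It is the first entry of some triple $(E,\mu_1,\mu_0)$ that is the image under $S^k$ of a tree triple. Repeated left mutation produces classes $\mu_{j+1}=t(E)\mu_j-\mu_{j-1}$, all lying in the plane $\chi(E,\cdot)=0$. Let $\omega>1$ solve $\omega+\omega^{-1}=t(E)$, and write $\mu_j=\omega^jw+\omega^{-j}w'$. Since $\chi(\mu_j,\mu_j)=1$ for all $j$, the vectors $w$ and $w'$ are isotropic, and $\chi(w,w')+\chi(w',w)=1$.

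By \eqref{roots}, the isotropic lines in this plane are spanned by $v(u_+)$ and $v(u')$, where $u'=(\ep-r)/(\sigma\Pi)<0$. Both $p$ and $t$ are positive on the $\mu_j$, whereas they have opposite signs on $v(u')$. Together with \eqref{uu}, this gives
\begin{equation}\label{branch}
\mu_j=M\omega^jv(u_+)+M'\omega^{-j}v(u'),\qquad MM'=-\frac1{8(u_+-u')^2}.
\end{equation}
So the centers $z(\mu_j)$ decrease to the right endpoint of $\acc(J_E)$. In the same way, repeated right mutation of a triple whose last entry is $E$ gives centers that increase to the left endpoint of $\acc(J_E)$. In particular $\acc(J_E)\subset(z_{k+1},z_k)$. Hence all $\beta_k$ lie in $\mathcal K$.

\begin{lemma}\label{disjoint}
The intervals $J_E$ have disjoint closures.
\end{lemma}

\begin{proof}
Suppose that $z(E)<z(E')$. Either $z(E')\geq z(\mu_0)$, or $E'$ occurs at finite depth in the tree below $(E,\mu_1,\mu_0)$. In both cases $z(\mu_j)<z(E')$ for some $j$. By the symmetric argument, $z(\mu_j)$ is smaller than one of the centers that increase to the left endpoint of $\acc(J_{E'})$. So $z(\mu_j)$ strictly separates the closures of $\acc(J_E)$ and $\acc(J_{E'})$.
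\end{proof}

\subsection{Steps accumulating from the left}

\begin{lemma}\label{affine}
Let $I$ be an open interval on which $C_\beta>\Lambda$, and suppose that on $I$ the function $C_\beta$ is affine or equal to $V$. Then for some $(a,b,p,q)\in\TT$, it equals $p/(a+\beta b)$ throughout $I$, or $q\alpha/(a+\beta b)$ throughout $I$.
\end{lemma}

\begin{proof}
Take a rational $\alpha\in I$ with even denominator, and take $E$ as in \eqref{attained}. Since $\alpha\neq z(E)$, the obstruction of $E$ is affine near $\alpha$. It touches $C_\beta$ from below at $\alpha$. This is impossible for the strictly concave function $V$. So $C_\beta$ is affine on $I$, and it agrees with the obstruction near $\alpha$.
\end{proof}

\begin{prop}\label{ascend}
Let $\beta\in\mathcal K$ be neither one of the $\beta_k$ nor the right endpoint of some $J_E$. Then $C_\beta$ has an infinite staircase.
\end{prop}

\begin{proof}
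If not, Lemma \ref{affine} applies on an interval just to the left of $\acc(\beta)$. By \eqref{unblocked}, the resulting affine function meets $V$ at $\acc(\beta)$. It cannot be $q\alpha/(a+\beta b)$, because this would be smaller than $V$ on the interval. So it is $p/(a+\beta b)$, and $\chi(E,v(u))=0$ for some $E\in\TT$.

By \eqref{roots}, there are two possibilities. Either $\ep\geq2$ and $u=u_+(E)$, or $\ep=1$ and $u=1/(\sigma\Pi)$. In the second case $E=S^kE_*$ and $u=\sigma^{-2k-1}$, so $\beta=\beta_k$. Both possibilities were excluded.
\end{proof}

\subsection{Steps accumulating from the right}

\begin{prop}\label{descend}
If $\beta$ is the right endpoint of $J_E$, then $C_\beta$ has an infinite staircase.
\end{prop}

\begin{proof}
By Lemma \ref{disjoint}, $\beta\in\mathcal K$. Write $u=u_+(E)$, and let $\mu_j=(a_j,b_j,p_j,q_j)$ be as in \eqref{branch}. As in the proof of \cite[Lemma 4.1]{U}, the relations $p_jq_j=2a_jb_j+1$ and $p_j+q_j=2(a_j+b_j)$ show that the obstruction of $\mu_j$ exceeds $\Lambda$ at $z(\mu_j)$ if and only if
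\begin{equation}\label{above}
(a_j-b_j)(a_j-\beta b_j)<1+\beta.
\end{equation}
Put $e=1-2u-u^2>0$. Then $1+\beta=2(1-u^2)/e$, $\theta(v(u))=0$, and $\theta(v(u'))=4(u'-u)(1+uu')/e$. By \eqref{branch}, the left side of \eqref{above} converges to
\[ 4u\,MM'\,\theta(v(u'))=\frac{2u(1+uu')}{(u-u')e}.\]
This limit is less than $1+\beta$ if and only if $u^3<-u'$. Since $r^2-\ep^2=\ep^2-2$, the latter inequality is equivalent to $(r+\ep)^4<\sigma^2\Pi^2(\ep^2-2)$. It holds by \eqref{Pibound}, because for $\ep\geq2$ we have
\[ (r+\ep)^4<\sigma^4\ep^4<\sigma^4(\ep+\sqrt2)^2(\ep^2-2).\]
So $C_\beta>\Lambda>V$ at a sequence of points decreasing to $\acc(\beta)$.

Suppose that there is no infinite staircase. Then $C_\beta$ is affine on an interval just to the right of $\acc(\beta)$. It equals $\Lambda$ at $\acc(\beta)$, so it exceeds $\Lambda$ throughout the interval, and in particular it is not constant. Lemma \ref{affine} then gives $E'\in\TT$ with $\chi(v(u),E')=0$. By \eqref{roots}, $E'$ has $\ep\geq2$ and $u=u_-(E')$. This contradicts Lemma \ref{disjoint}.
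\end{proof}

In this situation the obstruction of $E$ equals $V$ at $\acc(\beta)$. So $C_\beta$ is constant on $[z(E),\acc(\beta)]$, and all the steps accumulate from the right.

\begin{proof}[Proof of Theorem \ref{stairmain}]
Statement (i) implies (iii) by \eqref{accthm} and Theorem \ref{general}(i). Statement (iii) implies (ii) by \eqref{unblocked}, because $\acc(\beta_k)=z_k$ is rational. Statement (ii) implies (i) by Propositions \ref{ascend} and \ref{descend}.

It follows that the $\beta_k$ are the only points of $\mathcal K$ at which $\acc$ is rational. Since $\acc$ is continuous and strictly increasing, $\mathcal K$ contains no interval. Finally, an isolated point of $\mathcal K$ would either be a common endpoint of two intervals $J_E$, or be the point $1$ and an endpoint of one of them. The first is excluded by Lemma \ref{disjoint}, and the second by $u_-(E)>0$.
\end{proof}

\begin{thebibliography}{DHKRS}

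\bibitem[BHM]{BHM} M. Bertozzi, T. Holm, E. Maw, D. McDuff, G. Mwakyoma, A. R. Pires, and M. Weiler, \emph{Infinite staircases for Hirzebruch surfaces}, arXiv:2010.08567.

\bibitem[CG1]{CG} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. \textbf{112} (2019), 199--232.

\bibitem[CG2]{CG2} D. Cristofaro-Gardiner, \emph{Special eccentricities of rational four-dimensional ellipsoids}, Algebr. Geom. Topol. \textbf{22} (2022).

\bibitem[CFS]{CFS} D. Cristofaro-Gardiner, D. Frenkel, and F. Schlenk, \emph{Symplectic embeddings of four-dimensional ellipsoids into integral polydiscs}, arXiv:1604.06206.

\bibitem[CHMP]{CHMP} D. Cristofaro-Gardiner, T. Holm, A. Mandini, and A. R. Pires, \emph{On infinite staircases in toric symplectic four-manifolds}, arXiv:2004.13062.

\bibitem[DHKRS]{DHKRS} M. Dumnicki, B. Harbourne, A. K\"uronya, J. Ro\'e, and T. Szemberg, \emph{Very general monomial valuations of $\PP^2$ and a Nagata type conjecture}, arXiv:1312.5549.

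\bibitem[DLP]{DLP} J.-M. Dr\'ezet and J. Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 193--243.

\bibitem[E]{Ev} J. D. Evans, \emph{Weighted Seshadri constants and ellipsoid embeddings}, arXiv:2605.27574.

\bibitem[FHM]{FHM} C. Farley, T. Holm, N. Magill, J. Schroder, Z. Wang, M. Weiler, and E. Zabelina, \emph{Four-periodic infinite staircases for four-dimensional polydisks}, arXiv:2210.15069.

\bibitem[FM]{FM} D. Frenkel and D. M\"uller, \emph{Symplectic embeddings of 4-dim ellipsoids into cubes}, J. Symplectic Geom. \textbf{13} (2015), 765--847.

\bibitem[F]{Fr} R. Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem[GHK]{GHK} M. Gross, P. Hacking, and S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. \textbf{151} (2015), 265--291.

\bibitem[K]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

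\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. \textbf{58} (2001), 331--370.

\bibitem[M]{M1} N. Magill, \emph{Quadrilateral mutations and symplectic embeddings}, arXiv:2606.12729.

\bibitem[MM]{MM} N. Magill and D. McDuff, \emph{Staircase symmetries in Hirzebruch surfaces}, arXiv:2106.09143.

\bibitem[MMW]{MMW} N. Magill, D. McDuff, and M. Weiler, \emph{Staircase patterns in Hirzebruch surfaces}, arXiv:2203.06453.

\bibitem[MPW]{MPW} N. Magill, A. R. Pires, and M. Weiler, \emph{A classification of infinite staircases for Hirzebruch surfaces}, arXiv:2308.08065.

\bibitem[MS]{MS} D. McDuff and F. Schlenk, \emph{The embedding capacity of 4-dimensional symplectic ellipsoids}, Ann. of Math. \textbf{175} (2012), 1191--1282.

\bibitem[MSi1]{MSi1} D. McDuff and K. Siegel, \emph{Singular algebraic curves and infinite symplectic staircases}, arXiv:2404.14702.

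\bibitem[MSi2]{MSi2} D. McDuff and K. Siegel, \emph{Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing}, arXiv:2412.00561.

\bibitem[U]{U} M. Usher, \emph{Infinite staircases in the symplectic embedding problem for four-dimensional ellipsoids into polydisks}, arXiv:1801.06762.

\end{thebibliography}
\end{document}
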